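\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\psivdo}{$\Psi_H$DO}

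\begin{document}
\title{Noncommutative residue densities on CR and contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ponge obtained CR and contact invariants by integrating the logarithmic singularities of geometric projections in the Heisenberg calculus. We prove a pointwise theorem behind these results: the residue density of any geometric projection is the differential of a form given by a universal local formula. Neither compactness nor any condition on the Levi form is needed. The proof rests on a classification of all local densities whose integrals are invariant under deformations. It shows that, in every dimension, a contact invariant given by a local density is zero, and it proves the conjecture of Alexakis and Hirachi that the CR $Q$-curvature is a divergence. We also exhibit a nonzero deformation invariant of this kind on CR manifolds with degenerate Levi form.
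\end{abstract}

\maketitle

\section{Introduction}
The Szeg\"o kernel of a strictly pseudoconvex domain has a logarithmic singularity along the diagonal. Hirachi~\cite{Hi2} discovered that its coefficient integrates to a CR invariant. Boutet de Monvel showed that this is a contact invariant~\cite{Bo1}, and then that it is zero~\cite{Bo2}. Fefferman asked which other geometric operators produce invariants in this way. Ponge~\cite{Po1} answered with three families of projections $\Pi$ in the Heisenberg calculus. He proved that their noncommutative residues $\Res\Pi=\int_M\tr c_\Pi$ are CR or contact invariants, where $c_\Pi$ is the coefficient of the logarithmic singularity. He also stressed that the densities $\tr c_\Pi$ matter more than their integrals, and raised the problem of finding their local form.

In this paper we determine the form of these densities. Call a projection \emph{geometric} if its complete symbol is a universal local function of the geometric data. We prove that, for every geometric projection of order zero on CR or contact manifolds of dimension $2n+1$,
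\begin{equation}\label{eq:main}
 \tr c_\Pi=d\eta_\Pi ,
\end{equation}
where the $2n$-form $\eta_\Pi$ is \emph{natural}: its value at a point is a universal function of a finite jet of the data at that point (Theorem~\ref{thm:main}). Thus the integral of $\tr c_\Pi$ over a compact domain depends only on a finite jet of the data along the boundary. On a closed manifold it is zero, which explains its invariance. The locality of $\eta_\Pi$ is the substance of~\eqref{eq:main}, and it does not follow from de Rham's theorem.

The theorem covers the three families of~\cite{Po1}. These are the projections from the $\db_b$-complex with coefficients, under the $Y(q)$ conditions used there, the generalized Szeg\"o projections at all levels, and the projections from Rumin's complex (Theorems~\ref{thm:CR} and~\ref{thm:contact}). For the Levi metric of a strictly pseudoconvex manifold, $\eta_\Pi$ can be chosen polynomial in the Tanaka--Webster curvature and torsion and their derivatives. For the Szeg\"o kernel in dimension $3$ this is contained in a formula of Hirachi~\cite{Hi1}, which also shows that the density need not vanish pointwise. The closest result in higher dimension is that of Alexakis--Hirachi~\cite{AH} on K\"ahler and Sasakian manifolds.

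The first step of the proof is not limited to projections. We consider all natural densities whose integrals are unchanged by compactly supported deformations. Modulo differentials of natural forms, they are classified by an equivariant cohomology group of the set of allowed Levi forms (Theorem~\ref{thm:class}). This group vanishes for contact manifolds and for Levi-nondegenerate CR manifolds. This settles the contact half of Fefferman's question for \emph{all} geometric operators: no local density integrates to a nonzero contact invariant (Theorem~\ref{thm:nogo}). For pseudohermitian densities in dimension $3$ this goes back to Biquard--Herzlich--Rumin~\cite{BHR}; see also~\cite{RS}. We further obtain the conjecture of~\cite{AH} that the CR $Q$-curvature is a divergence (Corollary~\ref{cor:Q}).

When the Levi form may degenerate the group can be nonzero, and it then yields nonzero CR invariants (Proposition~\ref{prop:example}). So~\eqref{eq:main} requires a second step, in which $K$-theory shows that the class of a projection is always zero.

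Theorem~\ref{thm:class} is an analogue of Gilkey's theorem on Riemannian densities~\cite{Gi}. Its method, which compares an invariant variational bicomplex with Lie algebra cohomology, is due to Anderson and Anderson--Pohjanpelto~(\cite{An}, \cite{AP}; see also~\cite{TV}). The second step combines the odd-dimensional argument of Atiyah--Patodi--Singer~\cite{APS} with the Connes--Thom isomorphism, used as in~\cite{BvE} and~\cite{Ew}. For classical projections on closed manifolds, the integrated form of~\eqref{eq:main} is Wodzicki's theorem~\cite{Wo}. Our proof gives no closed formula for $\eta_\Pi$, and we do not treat CR invariants that vary under deformations.

Section~\ref{sec:setup} introduces natural forms and geometric operators. Section~\ref{sec:class} contains the classification and Section~\ref{sec:proj} the proof of~\eqref{eq:main}. The three families are treated in Section~\ref{sec:ex}. Two lemmas on symbol algebras are proved in the Appendix.

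\section{Natural forms and geometric operators}\label{sec:setup}
Throughout, $M$ is an oriented manifold of dimension $m=2n+1\geq3$. Cohomology has complex coefficients.

\subsection{Structures and natural forms}
A \emph{structure} on $M$ consists of a Riemannian metric $g$, a Hermitian bundle $\cE$ of rank $r\geq 0$ with a unitary connection, an auxiliary field $v$, and one of the following:\smallskip

(H) a nowhere vanishing real $1$-form $\theta$, with kernel $H$;\smallskip

(CR) a CR structure $T_{1,0}$ of rank $n$ and a CR holomorphic structure on $\cE$. In this case $H=\Re(T_{1,0}\oplus T_{0,1})$, and $\theta$ is the unit conormal of $H$ selected by the orientation.\smallskip

\noindent No compatibility between these data is required. The field $v$ is a section of a fixed finite sum of tensor bundles built from $TM$ and $\cE$. It is absent in the applications, but is needed in the proof of Theorem~\ref{thm:main}.

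Let $X_0$ be normal to $H$ with $\theta(X_0)=1$. An \emph{adapted frame} consists of $X_0$, a unitary frame of $\cE$, and a positive orthonormal frame of $H$ (resp.\ a unitary frame of $T_{1,0}$). These frames form a principal bundle with group
\[
 K=SO(2n)\times U(r)\qquad(\text{resp. } K=U(n)\times U(r)).
\]
In an adapted frame, the Levi form $L=d\theta|_H$ and the field $v$ give a point $y=(L,v)$ of $\cL\times V$. Here $\cL$ is the space of real $2$-forms on $\R^{2n}$ (resp.\ real $(1,1)$-forms on $\C^n$) and $V$ is a sum of tensor representations. A \emph{class} is a $K$-invariant open set $\cY\subset\cL\times V$. A structure is of class $\cY$ if $y\in\cY$ everywhere. The contact condition, strict pseudoconvexity and the conditions $Y(q)$ all define classes.

On an open subset of $\R^m$, with $\cE$ unitarily trivialized, we present structures by \emph{fields}. These are $g$, the connection form, $v$, and either $\theta$ or a pair $(F,e)$. Here $F$ is an immersion into $\C^{n+1}$, which induces the CR structure, and $e$ is a $GL_r(\C)$-valued function; a section $s$ of $\cE$ is CR when $es$ is. The fields satisfy no differential equation. Hence the space $\cJ$ of infinite jets of fields of class $\cY$ is open in the jet bundle of a fiber bundle over $\R^m$. Functions and forms on $\cJ$ are always smooth and of finite order. For maps between jet spaces, each finite jet of the image is a smooth function of a finite jet.

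Let $\Gamma$ be the pseudogroup generated by the orientation-preserving local diffeomorphisms of $\R^m$ and the unitary gauge transformations. In the case (CR) we add the local holomorphic automorphisms $(\phi,b)$ of the bundle $\C^{n+1}\times\C^r$, acting by $(F,e)\mapsto(\phi\circ F,(b\circ F)e)$. Then $\Gamma$ acts on the above fiber bundle, and so on $\cJ$.

\begin{definition}
A natural $p$-form is a $\Gamma$-invariant form $\sum_{|I|=p}\eta_I\,dx^I$ whose coefficients are functions on $\cJ$. A natural $m$-form $\omega$ is stationary if $\int\partial_s\omega(\varphi_s)=0$ for every smooth family of fields $\varphi_s$ on a ball which is independent of $s$ outside a compact set.
\end{definition}

An abstract CR structure need not be induced by an immersion. It is so induced to infinite order at any point, by a formal immersion which is unique up to a formal biholomorphism and is computed recursively from the jet of the structure. Therefore natural forms are the same thing as universal local formulas in the abstract structure, and an identity $\omega=d\eta$ between them holds on abstract CR manifolds too.

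\subsection{Heisenberg calculus}
We refer to~\cite{BG}, \cite{Po2} and~\cite{Po3} for the following facts. Let $X_0,\dots,X_{2n}$ be a local adapted frame, and let $\sigma(x,\xi)$ be the vector of classical symbols of the $-iX_j$. A \psivdo\ of order $k$ is, modulo smoothing operators, the quantization of $p(x,\sigma(x,\xi))$. Here $p\sim\sum_{j\geq 0} p_{k-j}$, and $p_l$ is homogeneous of degree $l$ under $(\xi_0,\xi')\mapsto(t^2\xi_0,t\xi')$.

We let $\cS$ be the Fr\'echet space of smooth functions on $\R^m\setminus0$ that are homogeneous of degree $0$. Principal symbols compose by a product $*_L$. It depends smoothly on the Levi form and is the pointwise product for $L=0$. Each homogeneous term in the symbol of $PQ$ is a finite sum of $*_L$-products of derivatives of terms of the two symbols, multiplied by monomials in $\xi$. The coefficients are smooth functions of a finite jet of the frame. The symbols and the frame may depend smoothly on parameters.

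The residue density of $P$ is
\begin{equation}\label{eq:cP}
 c_P(x)=|\det\sigma(x,\cdot)|^{-1}\res p(x,\cdot)\,dx .
\end{equation}
Here $\res p$ is a constant multiple of the integral of $p_{-(2n+2)}\,\iota_Ed\xi$ over the unit sphere, and $E$ generates the dilations. By Stokes' formula, $\res$ vanishes on $\xi$-derivatives. The functional $\Res P=\int\tr c_P$ is a trace. On a noncompact manifold, $\Res[P,Q]=0$ holds as soon as one of the symbols is compactly supported in $x$.

\subsection{Geometric operators}
\begin{definition}
Let $W$ be a finite-dimensional representation of $K$. A geometric operator assigns to each structure of class $\cY$ a \psivdo\ of fixed integer order, modulo smoothing operators, on the bundle associated with $W$. We require that:

(i) the assignment commutes with isomorphisms and with restriction to open sets;

(ii) each homogeneous term of the symbol at $x$ is a smooth function of $\xi$ and of a finite jet at $x$ of the structure and of the frame.

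\noindent A geometric projection is a geometric operator $\Pi$ of order $0$ such that $\Pi^2=\Pi$.
\end{definition}

Geometric operators are stable under products and asymptotic sums. If $P$ is geometric, then $\tr c_P$ is a natural $m$-form.

A \emph{natural symbol} is a $\Gamma$-invariant and $K$-equivariant smooth function of a finite jet and an adapted frame, with values in $\cS\otimes\End W$. The principal symbol of a geometric operator of order $0$ is natural.

Conversely, every natural symbol $p$ arises in this way. Indeed, take the metric for which the adapted frames are orthonormal. Projecting its Levi-Civita connection onto $\mathfrak{so}(2n)$ (resp.\ $\mathfrak u(n)$) gives a natural connection that preserves $X_0$ and $H$. Its exponential map, together with parallel transport, carries the inverse Fourier transform of $p$ to a kernel near the diagonal. This is the kernel of a \psivdo\ with principal symbol $p$ (see, e.g.,~\cite{vEY}). The construction is natural, and (ii) follows by Taylor expansion of the exponential map and of the parallel transport.

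\section{Local densities with invariant integrals}\label{sec:class}

\subsection{Invariant forms on the jet space}
Let $\cG$ be the space of infinite jets of elements of $\Gamma$ at the origin of $\R^m$ and, in the case (CR), of $\C^{n+1}$. We write the points of $\R^m$ as $(x',u)\in\R^{2n}\times\R$ or as $(z,u)\in\C^n\times\R$. The group $K$ acts linearly on $\R^m$, $\C^{n+1}$ and $\C^r$, and so it acts on $\cG$ on the right.

For $y=(L,v)\in\cY$ let $j(y)$ be the jet at $0$ of the following fields. The metric is Euclidean, the connection is trivial, the auxiliary field is constantly $v$, and
\[
 \theta=du+\tfrac12L(x',dx')\qquad(\text{resp. } F=(z,u+iq_L(z)),\ e=1).
\]
Here $q_L$ is the Hermitian form for which the Levi form at $0$ is $L$.

\begin{lemma}\label{lem:normal}
The map $\iota:\cG\times_K\cY\to\cJ$, $[\gamma,y]\mapsto\gamma\cdot j(y)$, is a $\Gamma$-equivariant homotopy equivalence.
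\end{lemma}
\begin{proof}
Take $j\in\cJ$ and an adapted frame at its base point. The exponential map of $g$ and radial parallel transport in $\cE$ give a formal chart and a formal unitary trivialization. In the case (CR), expand $F$ and $e$ in this chart as series in $(z,\bar z,u)$, and set
\[
 \phi(z,w)=F(z,0,w),\qquad b(z,w)=e(z,0,w).
\]
As $F$ is an immersion and $\partial_{\bar z}F(0)=0$, the pair $(\phi,b)$ is a formal holomorphic automorphism. Altogether we obtain an element $\gamma\in\cG$, which we call a \emph{normal chart} of $j$. The construction is $\Gamma$-equivariant, and changing the frame by $k\in K$ replaces $\gamma$ by $\gamma k$. Thus $\rho(j)=[\gamma,y]$ is an equivariant map, and $\rho\circ\iota=\mathrm{id}$.

The standard frame is adapted for both $\gamma^{-1}j$ and $j(y)$. These two jets have the same $\theta(0)$ (resp.\ the same $1$-jet of $F$ and the same $e(0)$). Once these are fixed, the Levi form at $0$ is an affine function of the jet. Hence the standard frame stays adapted, with the same value of $y$, along the segment between the two jets. Therefore
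\begin{equation}\label{eq:homotopy}
 h_t(j)=\gamma\cdot\big((1-t)j(y)+t\,\gamma^{-1}j\big),\qquad 0\le t\le 1,
\end{equation}
lies in $\cJ$. It does not depend on the frame, because $K$ acts linearly on the fields. This is an equivariant homotopy from $\iota\circ\rho$ to the identity.
\end{proof}

\begin{lemma}\label{lem:deRham}
The complex of $\Gamma$-invariant forms on $\cJ$ has cohomology $H^m_K(\cY)$ in degree $m$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:normal} we may replace $\cJ$ by $\cG\times_K\cY$. Let $\fg$ be the formal Lie algebra of $\Gamma$. The Maurer--Cartan form identifies the invariant forms on $\cG$ with the complex $C^*(\fg)$ of continuous cochains. So we have to compute the cohomology of the $K$-basic part of $C^*(\fg)\otimes\Omega^*(\cY)$.

Let $W_k$ be the Lie algebra of formal vector fields in $k$ variables, and set $\mathfrak a_k=W_k\ltimes\mathfrak{gl}_r[[x_1,\dots,x_k]]$. By Khoroshkin's extension~\cite{Kh} of the Gelfand--Fuks theorem~\cite{GF}, $C^*(\mathfrak a_k)$ is quasi-isomorphic to the Weil algebra of $\mathfrak{gl}_k\oplus\mathfrak{gl}_r$ modulo the ideal generated by the homogeneous polynomials of degree $>k$. The Weil algebra is acyclic and this ideal starts in degree $2k+2$. Thus $H^q(\mathfrak a_k)=0$ for $0<q\leq2k$. The complexification of $\fg$ is $\mathfrak a_m$ in the case (H), and $\mathfrak a_m\oplus\mathfrak a_{n+1}\oplus\mathfrak a_{n+1}$ in the case (CR). In both cases
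\[
 H^q(\fg)=0\qquad\text{for }0<q\leq m+1 .
\]

It follows that $\Omega^*(\cY)\to C^*(\fg)\otimes\Omega^*(\cY)$ is an isomorphism on cohomology in degrees $\leq m+1$. By the spectral sequence of the Cartan model, it is an isomorphism on equivariant cohomology in degree $m$. Finally, a $K$-equivariant projection of $\fg$ onto the Lie algebra of $K$ is a connection in $C^*(\fg)$. By Cartan's theorem~\cite[Chaps.~5--6]{GS}, the equivariant cohomology of $C^*(\fg)\otimes\Omega^*(\cY)$ is then its basic cohomology.
\end{proof}

Let $\Omega^{p,s}$ be the space of invariant forms on $\cJ$ of horizontal degree $p$ and vertical degree $s$, and write $d=d_h+d_v$ as usual~\cite{An}. The natural forms are the elements of $\Omega^{p,0}$, and $d_h$ is their exterior differential on $M$. An element of $\Omega^{p,s}$ is an alternating multilinear differential operator in $s$ variations of the fields, with values in $p$-forms. Its total order in the variations is well defined.

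\begin{lemma}\label{lem:rows}
1) If $s\geq1$ and $p<m$, every $d_h$-closed element of $\Omega^{p,s}$ lies in $d_h\Omega^{p-1,s}$.

2) Every element of $\Omega^{m,1}$ has order $0$ modulo $d_h\Omega^{m-1,1}$.
\end{lemma}
\begin{proof}
The operators of total order $\leq k$, and their symbols of order $k$, are the sections of $\Gamma$-equivariant vector bundles of finite rank over $\cJ$. Such a bundle has an invariant metric: take any metric, transport it from $\gamma^{-1}j$ to $j$ by a normal chart $\gamma$ of $j$, and average over these charts. Hence equivariant surjections between these bundles, or their equivariant subbundles, split equivariantly.

A symbol is a polynomial in $s$ covectors $\zeta_1,\dots,\zeta_s$, and $d_h$ acts on symbols as the exterior product by $\zeta_1+\dots+\zeta_s$. The $m$ components of this covector are independent linear forms. So we get a Koszul complex, which is exact in degrees $p<m$. The same is true of its alternating part. For $s=1$ it is also exact in degree $m$ on symbols of positive order.

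Let $\beta$ be as in 1) or 2), of order $k\geq1$. By the above, its symbol is the image of an invariant symbol, which in turn lifts to an invariant operator $\beta'$. Then $\beta-d_h\beta'$ has order $<k$. By induction we reach order $0$. In case 1) a closed element of order $0$ vanishes, again by exactness.
\end{proof}

\subsection{The classification}
\begin{theorem}\label{thm:class}
For every class $\cY$, of type (H) or (CR), there is an isomorphism
\[
 \alpha:\ \frac{\{\text{stationary natural $m$-forms}\}}{\{d\eta:\ \eta\text{ a natural $2n$-form}\}}\ \longrightarrow\ H^{2n+1}_K(\cY).
\]
If a class $\cY'\subset\cL\times V\times V'$ projects into $\cY$, then $\alpha$ commutes with pullback from $\cY$ to $\cY'$.
\end{theorem}
\begin{proof}
Let $\Theta=\sum_s\Theta_s$, with $\Theta_s\in\Omega^{m-s,s}$, be closed. The first variation of $\Theta_0$ is $d_v\Theta_0=-d_h\Theta_1$, so $\Theta_0$ is stationary. If $\Theta$ is the differential of an invariant form, then $\Theta_0\in d_h\Omega^{m-1,0}$. By Lemma~\ref{lem:deRham} it suffices to show that the resulting map $[\Theta]\mapsto[\Theta_0]$ is bijective.

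Let $\Theta_0$ be stationary. By Lemma~\ref{lem:rows} we can write $d_v\Theta_0=\epsilon-d_h\Theta_1$ with $\epsilon$ of order $0$. Then $\epsilon$ is the Euler--Lagrange expression of $\Theta_0$, and so it vanishes. Now $d_v\Theta_1$ is $d_h$-closed, hence equal to $-d_h\Theta_2$ for some $\Theta_2$, and so on. At the last step $d_v\Theta_m\in\Omega^{0,m+1}$ is $d_h$-closed, hence zero. Thus $\sum\Theta_s$ is closed, which proves surjectivity.

Suppose that $\Theta$ is closed and $\Theta_0=d_h\eta$. After subtracting the full differential of $\eta$, the first nonzero component $\Theta_s$ has $s\geq1$. It is $d_h$-closed, so $\Theta_s=d_h\Xi$. Subtracting $d\Xi$ and repeating shows that $\Theta$ is exact. This proves injectivity.

The last assertion holds because $\iota$ commutes with forgetting auxiliary fields.
\end{proof}

\begin{remark}\label{rem:CW}
The isomorphism in Lemma~\ref{lem:deRham} is the Chern--Weil map. So if $M$ is covered by fields related by elements of $\Gamma$, the de Rham class of a stationary form $\omega$ on $M$ is the characteristic class $y^*\alpha(\omega)$. This applies to a real hypersurface in a complex manifold, with $\cE$ the restriction of a holomorphic bundle.
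\end{remark}

\subsection{Consequences}
Recall that a CR manifold is $\kappa$-strictly pseudoconvex when its Levi form is nondegenerate with $\kappa$ negative eigenvalues.

\begin{theorem}\label{thm:nogo}
Let $\omega$ be a natural form of top degree of one of the following kinds.

(i) It is built from a contact form $\theta$, a calibrated almost complex structure $J$ and a Hermitian bundle $\cE$ with connection. Its integral over closed manifolds depends only on the contact structure and on the isomorphism class of $\cE$.

(ii) It is defined on $\kappa$-strictly pseudoconvex structures of type (CR), without auxiliary field. Its integral over closed manifolds is invariant under deformations of the structure.

\noindent Then $\omega$ is the differential of a natural form. In particular, its integral is zero.
\end{theorem}
\begin{proof}
(i) Let $\cY$ be the class of $2$-forms with $L^n>0$. Given $\theta$ and any metric $g$, the polar decomposition of $d\theta|_H$ gives a calibrated $J$. Every calibrated $J$ is obtained from its own metric $g_{\theta,J}=d\theta(\cdot,J\cdot)+\theta^2$. So we may regard $\omega$ as a natural form of class $\cY$, and put $g=g_{\theta,J}$ at the end.

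By Darboux's theorem, any germ of structure extends to the standard contact sphere. By Gray's theorem, the integral of $\omega$ over the sphere is constant under deformations. Hence the Euler--Lagrange expression of $\omega$ vanishes, and $\omega$ is stationary. The polar decomposition retracts $\cY$ equivariantly onto $SO(2n)/U(n)$. Thus $H_K^*(\cY)=H^*(BU(n)\times BU(r))$, which is zero in odd degree. We conclude by Theorem~\ref{thm:class}.

(ii) In suitable holomorphic coordinates, a $\kappa$-strictly pseudoconvex germ of hypersurface is a quadric up to terms of higher weight. After a dilation and a cut-off it becomes part of a closed $\kappa$-strictly pseudoconvex hypersurface of $\C P^{n+1}$. Hence $\omega$ is stationary. This time $\cY$ retracts onto $U(n)/(U(\kappa)\times U(n-\kappa))$, so again $H^*_K(\cY)$ is zero in odd degree.
\end{proof}

Part (i) applies to the residue density of any geometric operator, and equally to local heat coefficients. Part (ii) fails when the Levi form is allowed to degenerate.

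\begin{proposition}\label{prop:example}
Consider oriented CR $5$-manifolds with nowhere vanishing Levi form, equipped with a CR holomorphic line bundle. There is a stationary natural form on this class whose integral over some closed manifold is nonzero.
\end{proposition}
\begin{proof}
Here $\cY=\cL\setminus0$ retracts onto the unit sphere of $\R\oplus\mathfrak{su}(2)$. This representation has a fixed vector, so its Euler class is zero. Hence some $\varepsilon\in H^3_K(\cY)$ restricts to the generator of $H^3(S^3)$. Choose $\omega$ with $\alpha(\omega)=\varepsilon\,c_1(\cE)$.

Let $T=\C/(\Z+i\Z)$, and use coordinates $z_k=x_k+iy_k$, $k=1,2$, and $w=u+iu'$ on $T^3$. Let $M$ be the hypersurface $u'=f(x_1,y_1,x_2)$, with $f$ real and periodic. The bundle $T_{1,0}$ is trivial, and the Levi form is proportional to the complex Hessian of $f$. Up to a linear isomorphism, this Hessian is
\[
 \Phi=(f_{x_1x_1}+f_{y_1y_1},\ \nabla f_{x_2})\in\R\oplus\R^3 .
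\]
For generic $f$, the function $f_{x_2}$ is Morse and its critical points have distinct coordinates $(x_1,y_1)$. By adding a function of $(x_1,y_1)$ to $f$, we can make the first component of $\Phi$ positive at one critical point and negative at all the others. Then $\Phi$ has no zero. The map $\Phi/|\Phi|:\R^3/\Z^3\to S^3$ takes the regular value $(1,0)$ exactly once, so it has degree $\pm1$.

The form $dy_2\wedge du-dx_2\wedge du'$ is integral and of type $(1,1)$. It is therefore the Chern class of a holomorphic line bundle on $T^3$. The restriction $\cE$ of this bundle to $M$ has $c_1(\cE)=[dy_2\wedge du]$. By Remark~\ref{rem:CW} we get $\int_M\omega=\pm1$.
\end{proof}

Since $\omega$ is stationary, its integral does not depend on the metrics or on the connection. It is thus a CR invariant of $(M,\cE)$.

We now consider strictly pseudoconvex CR manifolds with a positive contact form $\theta$. Let $\nabla$ be the Tanaka--Webster connection. A \emph{pseudohermitian divergence} is a form
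\[
 (\nabla_aU^a+\nabla_{\bar a}U^{\bar a})\,\theta\wedge d\theta^n ,
\]
where $U^a$ and $U^{\bar a}$ are universal linear combinations of contractions of products of covariant derivatives of the curvature and torsion.

\begin{proposition}\label{prop:poly}
Let $\omega$ be a stationary natural form built from a strictly pseudoconvex CR structure and $\theta$. If $\omega$ is unchanged by constant rescalings of $\theta$, then it is a pseudohermitian divergence.
\end{proposition}
\begin{proof}
The class of positive Levi forms is convex, so Theorem~\ref{thm:class} gives $\omega=d\eta$. We evaluate $\eta$ on the Levi metric of $\theta$.

Use exponential coordinates of $\nabla$ at $x$, associated with a unitary frame. The Taylor coefficients of the radially parallel frame are polynomials in the components $R$ of the covariant derivatives of the curvature and pseudohermitian torsion at $x$. The same then holds for the metric, and for the formal immersion normalized by $F(z,0,u)=(z,u)$. The value $R=0$ is that of the Heisenberg group. As $\cJ$ is open, the components of $\eta(x)$ are therefore given, for small $R$, by a smooth function defined near $0$ in a finite-dimensional vector space. By averaging we may assume that this function is $U(n)$-equivariant.

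Replacing $\theta$ by $t^{-2}\theta$ multiplies each component of $R$ by a positive power of $t$. By Taylor's formula, $\eta(t^{-2}\theta)$ has an expansion in integer powers of $t$ as $t\to0$, in the $C^\infty$ topology. Its coefficients are equivariant polynomials in $R$. Since $d\eta(t^{-2}\theta)=\omega$, the coefficient $\eta_0$ of $t^0$ satisfies $d\eta_0=\omega$.

Write $\eta_0=\iota_U(\theta\wedge d\theta^n)$. By Weyl's theorem on the invariants of $U(n)$, the components of $U$ are sums of contractions. The Reeb component contributes $\nabla_0U^0$, which is a constant multiple of $(\nabla_a\nabla^a-\nabla_{\bar a}\nabla^{\bar a})U^0$. So it can be absorbed into the other two.
\end{proof}

\begin{corollary}\label{cor:Q}
Let $Q$ be the CR $Q$-curvature of Fefferman--Hirachi~\cite{FH}. In every dimension, $Q\,\theta\wedge d\theta^n$ is a pseudohermitian divergence.
\end{corollary}
\begin{proof}
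This form is natural and scale invariant. By Marugame~\cite[Thm.~1.1]{Ma}, its integral over any closed strictly pseudoconvex manifold is zero. Hence it is stationary, as in the proof of Theorem~\ref{thm:nogo}, and Proposition~\ref{prop:poly} applies.
\end{proof}

\section{Residue densities of geometric projections}\label{sec:proj}
In this section equalities of operators hold modulo smoothing operators. A natural form is called \emph{naturally exact} if it is the differential of a natural form.

\begin{lemma}\label{lem:stat}
If $\Pi$ is a geometric projection, then $\tr c_\Pi$ is stationary.
\end{lemma}
\begin{proof}
Consider a family of fields on a ball, independent of $s$ outside a compact set. Choose adapted frames and complete symbols $p_s$ for $\Pi_s$ that are smooth in $s$ and have the same property. The bundle $H$ may vary with $s$. Write $\dot\sigma=A(x)\sigma$. Differentiating $p_s(x,\sigma_s(x,\xi))$ shows that $\dot\Pi$ is a \psivdo\ of order $\leq1$, with symbol
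\[
 \dot p+(A\xi)\cdot\partial_\xi p=\dot p-(\tr A)p+\sum_j\partial_{\xi_j}\big((A\xi)_j\,p\big).
\]
This symbol is compactly supported in $x$. The last sum is killed by $\res$, and the logarithmic derivative of $|\det\sigma|^{-1}$ is $-\tr A$. So~\eqref{eq:cP} gives $\partial_sc_\Pi=c_{\dot\Pi}$.

From $\Pi^2=\Pi$ we get $\dot\Pi=\dot\Pi\Pi+\Pi\dot\Pi$ and $\Pi\dot\Pi\Pi=0$. Therefore
\begin{equation}\label{eq:dot}
 \dot\Pi=[[\dot\Pi,\Pi],\Pi],
\end{equation}
and so $\int\partial_s\tr c_\Pi=\Res\dot\Pi=0$.
\end{proof}

\begin{lemma}\label{lem:comm}
If $P$ and $Q$ are geometric, then $\tr c_{[P,Q]}$ is naturally exact.
\end{lemma}
\begin{proof}
By the composition formula, $f\mapsto\tr c_{[f,P]Q}$ is a differential operator on functions, and it kills the constants. Using the Levi-Civita connection, we can write it uniquely as $\sum_{k\geq1}\langle b_k,\nabla^kf\rangle$, where the $b_k$ are symmetric tensor densities. They are natural by uniqueness. For compactly supported $f$ the trace property gives $\Res(f[P,Q])=\Res([f,P]Q)$. Integrating by parts we obtain
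\[
 \tr c_{[P,Q]}=\sum_{k\geq1}(-1)^k\operatorname{div}^kb_k .\qedhere
\]
\end{proof}

The next lemma is a local form of the homotopy invariance proved in~\cite[Sect.~3]{Po1}.

\begin{lemma}\label{lem:symbol}
Every idempotent natural symbol $\pi$ is the principal symbol of a geometric projection $\Pi$. The class $\alpha(\pi):=\alpha(\tr c_\Pi)\in H^m_K(\cY)$ depends only on $\pi$. It is additive under direct sums. It is invariant under smooth homotopies of idempotent natural symbols, and under conjugation by invertible natural symbols.
\end{lemma}
\begin{proof}
Let $P$ be a geometric operator with principal symbol $\pi$. Then $P-P^2$ has order $\leq-1$, and the binomial series defines a geometric projection
\begin{equation}\label{eq:lift}
 \Pi=\tfrac12+(P-\tfrac12)\big(1-4(P-P^2)\big)^{-1/2}.
\end{equation}
Its principal symbol is $\pi$, and $\Pi=P$ if $P$ is already a projection.

Suppose that the principal symbols of $\Pi_0$ and $\Pi_1$ are joined by a homotopy, possibly constant. Quantize it, correct it linearly in $t$ so that its endpoints are $\Pi_0$ and $\Pi_1$, and apply~\eqref{eq:lift}. We get a smooth path of geometric projections $\Pi_t$. By~\eqref{eq:dot} and Lemma~\ref{lem:comm} we have $\partial_t\tr c_{\Pi_t}=d\eta_t$, with $\eta_t$ natural and smooth in $t$. Integrating in $t$ shows that $\tr c_{\Pi_1}-\tr c_{\Pi_0}$ is naturally exact.

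The inverse of an invertible natural symbol is natural, by Lemma~\ref{lem:inv}. So its quantization $U$ has a geometric parametrix, and $U\Pi U^{-1}-\Pi=[U,\Pi U^{-1}]$. This gives the invariance under conjugation. Additivity is clear.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $\Pi$ be a geometric projection on any class of structures of type (H) or (CR) in dimension $2n+1$. Then there is a natural $2n$-form $\eta_\Pi$ such that $\tr c_\Pi=d\eta_\Pi$.
\end{theorem}
\begin{proof}
Let $\pi$ be the principal symbol of $\Pi$. By Theorem~\ref{thm:class} we have to show that $\alpha(\pi)=0$. The homotopy~\eqref{eq:homotopy} preserves the adapted frames and the Levi form. Composing $\pi$ with it, we may assume that $\pi$ depends only on $y$. Thus $\pi$ is an equivariant smooth map $\cY\to\cS\otimes\End W$ with $\pi*_L\pi=\pi$. We call such a map a \emph{family}.

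By Thom's theorem, the rational homology of $EK\times_K\cY$ is spanned by closed manifolds. So let $B$ be a closed manifold, $P\to B$ a principal $K$-bundle, and $y=(L,v):P\to\cY$ an equivariant smooth map. It is enough to prove that $y^*\alpha(\pi)=0$ in $H^m(B)$.

\smallskip\emph{Step 1: passing to $K$-theory.}
Let $\cA(P,L)$ be the algebra of equivariant smooth maps $P\to\cS$, with the product $*_L$. An equivariant idempotent $e:P\to\cS\otimes\End W$ defines a class in $K_0(\cA(P,L))$, and these classes generate the group.

Every such $e$ can be written as $\pi\circ y$ for some class $\cY$, some family $\pi$ on it, and some $y=(L,v)$. Indeed, by the Mostow--Palais theorem there is an equivariant embedding $i$ of $P$ in a representation $V''$ of $K$. We may take for $V''$ a sum of tensor representations, since every representation of $K$ is a summand of one. Extend $e$ to an invariant tubular neighborhood of $i(P)$ by means of the retraction. For $(L',v'')$ near the image of $(L,i)$, set
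\[
 \pi(L',v'')=\frac1{2\pi\sqrt{-1}}\int_{|\lambda-1|=1/2}(\lambda-e(v''))^{-1}d\lambda ,
\]
the inverse being taken for $*_{L'}$. By Lemma~\ref{lem:inv} this is a family, and $\pi\circ(L,i)=e$.

We claim that $y^*\alpha(\pi)$ depends only on the $K_0$-class of $\pi\circ y$. Suppose that $\pi\circ y$ and $\pi'\circ y'$ have the same class, where $y'=(L,v')$. Adding identity and zero matrices does not change $\alpha$. After doing so, we may assume that the two idempotents are conjugate by an equivariant invertible symbol $u$ on $P$. Pull both families back to an invariant neighborhood of the image of $(L,v,v',i)$ in $\cL\times V\times V'\times V''$, and extend $u$ as a function of $v''$. By Lemma~\ref{lem:inv}, $u$ is invertible on a smaller neighborhood.

The family $\pi''=u\pi u^{-1}$ agrees with $\pi'$ on the image of $P$. Hence $\pi'\pi''+(1-\pi')(1-\pi'')$ equals $1$ there. It is invertible nearby, and it conjugates $\pi''$ to $\pi'$. The claim now follows from Lemma~\ref{lem:symbol} and the last assertion of Theorem~\ref{thm:class}.

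We thus obtain homomorphisms
\[
 \alpha_{P,L}:K_0(\cA(P,L))\longrightarrow H^m(B),\qquad[\pi\circ y]\longmapsto y^*\alpha(\pi).
\]
They commute with pullback by smooth maps of closed manifolds. We have to show that they vanish.

\smallskip\emph{Step 2: reduction to $L=0$.}
By Lemma~\ref{lem:K}, any $x\in K_0(\cA(P,L))$ is the value at $t=1$ of a class in $K_0(\cA(P\times[0,1],tL))$. Let $x_0$ be the value of this class at $t=0$. Pull the class back to $B\times S^1$ by a smooth surjection $S^1\to[0,1]$. All the slices $B\to B\times S^1$ are homotopic, so $\alpha_{P,L}(x)=\alpha_{P,0}(x_0)$.

\smallskip\emph{Step 3: the case $L=0$.}
The product is now pointwise, and $\cA(P,0)=C^\infty(\Sigma)$ with $\Sigma=P\times_KS^{2n}$. Let $\Delta$ be the spinor module of $\R^{2n+1}$, so that $\Delta\otimes\Delta$ is a representation of $SO(2n+1)$. For a unit vector $\xi$, let $\beta(\xi)$ be the positive spectral projection of selfadjoint Clifford multiplication by $\xi$ on the first factor. Then $\beta$ is a $K$-equivariant idempotent on $S^{2n}$, and its Chern character has a nonzero component of top degree.

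By the Leray--Hirsch theorem, $K^0(\Sigma)\otimes\mathbb Q$ is spanned by the idempotents $q\otimes1$ and $q\otimes\beta$, where $q$ is a smooth map from $B$ to a complex Grassmannian $\mathrm{Gr}$. Let $B_K$ be a closed manifold that approximates $BK$ to a sufficiently high degree. These idempotents are pulled back from $B_K\times\mathrm{Gr}$. Since $K$ is compact and connected and $m$ is odd, we have $H^m(B_K\times\mathrm{Gr})=0$. Hence $\alpha_{P,0}=0$.
\end{proof}

\begin{remark}
For contact manifolds and Levi-nondegenerate CR manifolds we have $H^m_K(\cY)=0$. There the theorem already follows from Lemma~\ref{lem:stat} and Theorem~\ref{thm:class}, and the Appendix is not needed.
\end{remark}

\section{The $\db_b$-complex, Szeg\"o projections and the contact complex}\label{sec:ex}
We use the notation of~\cite{Po1}. In particular, $\Pi_0(D)$ is the orthogonal projection onto $\ker D$. On a noncompact manifold the projections below are defined, modulo smoothing operators, by the parametrix formulas in the proofs.

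\begin{theorem}\label{thm:CR}
Let $M$ be an oriented CR manifold with a Hermitian metric as in~\cite[Sect.~4]{Po1}, and let $\cE$ be a Hermitian CR holomorphic bundle. Let $\Pi$ be one of the following projections on $\cE$-valued $(0,q)$-forms:

(i) $\Pi_0(\db_{b,\cE;q})$, when $Y(q+1)$ holds;

(ii) $\Pi_0(\db^*_{b,\cE;q})$, when $Y(q-1)$ holds;

(iii) the Szeg\"o projection $S_{b,\cE;q}$, when both conditions hold.

\noindent Here $Y(-1)$ and $Y(n+1)$ are void. Then $\tr c_\Pi=d\eta_\Pi$, where $\eta_\Pi$ is a universal local function of the CR structures and of the metrics. If $M$ is strictly pseudoconvex with a Levi metric and $\cE$ is the trivial Hermitian line bundle, then $\tr c_\Pi$ is a pseudohermitian divergence.
\end{theorem}
\begin{proof}
The condition $Y(p)$ is open, and so it defines a class. On this class the Kohn Laplacian in degree $p$ has an invertible principal symbol, whose inverse is a smooth function of the Levi form (see~\cite{BG}, \cite[Chap.~3]{Po3}). Hence its parametrix $N_p$ is geometric. The projections (i) and (ii) are
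\[
 1-\db_{b,\cE}^*N_{q+1}\db_{b,\cE}\qquad\text{and}\qquad1-\db_{b,\cE}N_{q-1}\db^*_{b,\cE},
\]
and (iii) is their sum minus $1$. So all three are geometric, and Theorem~\ref{thm:main} applies.

It remains to choose the connection on $\cE$ canonically. The unitary connections that extend $\db_{b,\cE}$ agree along $H$. Two of them differ by $\theta\otimes C$, with $C$ skew-Hermitian, and their curvatures on $H$ differ by $L\otimes C$. A nonvoid condition $Y(p)$ forces $L\neq0$. So exactly one of these connections has its curvature on $H$ orthogonal to $L$, and we use that one.

The last assertion follows from Lemma~\ref{lem:stat} and Proposition~\ref{prop:poly}, since the projections are unchanged by constant rescalings of $\theta$.
\end{proof}

In particular, for $n\geq2$ the density whose integral is Hirachi's invariant~\cite{Hi2} is a pseudohermitian divergence.

The definition of a generalized Szeg\"o projection prescribes only the principal symbol. To get a density that is a local function of the structure, the lower order terms must be chosen geometrically.

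\begin{theorem}\label{thm:contact}
Let $M$ carry a contact form $\theta$, a calibrated almost complex structure $J$ and a Hermitian bundle $\cE$ with connection. Geometric generalized Szeg\"o projections on $\cE$ exist at every level $k\geq0$. Let $\Pi$ be any of them, or one of the projections $\Pi_0(d_{R,k})$ and $\Pi_0(D_{R,n})$ of the contact complex. Then $\tr c_\Pi=d\eta_\Pi$, where $\eta_\Pi$ is a universal local function of these data.
\end{theorem}
\begin{proof}
As in the proof of Theorem~\ref{thm:nogo}, we regard $J$ as a function of $(\theta,g)$. The Szeg\"o symbol $s_k\otimes\mathrm{id}_\cE$ of~\cite[Sect.~5]{Po1} is then an idempotent natural symbol, so Lemma~\ref{lem:symbol} lifts it to a geometric projection. On a closed manifold, a smoothing correction turns the latter into a true projection~\cite[Appendix]{Po1}.

The projections of the contact complex are expressed in~\cite[Sect.~6]{Po1} by means of its differentials, their adjoints and the parametrices of the contact Laplacians. In frames that are unitary for $g_{\theta,J}$ these Laplacians have constant invertible principal symbols. So the projections, extended by zero to $\Lambda^*_\C T^*M$, are geometric. In both cases Theorem~\ref{thm:main} applies.
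\end{proof}

\appendix
\setcounter{section}{1}
\setcounter{theorem}{0}
\section*{Appendix}
We prove the two facts about symbols used in Section~\ref{sec:proj}. For tangent group bundles they are known (see~\cite[Sect.~3.3]{Po3} and~\cite[Thm.~9.12]{Ew}). We need them for arbitrary families of Levi forms.

A symbol $p\in\cS$ is determined by the functions $p_\pm(\xi')=p(\pm1,\xi')$. They lie in the space $C_b^\infty(\R^{2n})$ of functions with all derivatives bounded. With a suitable sign convention, $(p*_Lq)_\pm$ is the Moyal product $p_\pm\#_{\pm L}q_\pm$. Left multiplication by $p_\pm$ is the operator $\lambda_\pm(p)$ on $L^2(\R^{2n})$ with Weyl symbol $p_\pm(\xi'\pm Lx'/2)$. By the Calder\'on--Vaillancourt theorem, its norm is bounded by a seminorm of $p_\pm$ in $C^\infty_b$, locally uniformly in $L$.

The product $*_L$ is pointwise along $\xi_0=0$, and it respects the filtration by the order of vanishing there. The symbols that are flat along $\xi_0=0$ form an ideal $I$. They correspond to the pairs of Schwartz functions $p_\pm$.

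\begin{lemma}\label{lem:inv}
A matrix $p$ over $\cS$ is invertible for $*_L$ if and only if both operators $\lambda_\pm(p)$ are invertible. If $(p_s,L_s)$ depends smoothly on a parameter $s$, then invertibility is an open condition on $s$, and the inverse is smooth in $s$.
\end{lemma}
\begin{proof}
Necessity is clear. Suppose that the $\lambda_\pm(p)$ are invertible. By Beals' theorem~\cite{Be}, their inverses have Weyl symbols in $C_b^\infty$, with bounds that depend only on the norms of the inverses and on bounds for $p$ and $L$. These symbols inherit the invariance under the translations that fix $\xi'\pm Lx'/2$. So the inverses are left multiplications by matrices $b_\pm$ over $C_b^\infty(\R^{2n})$.

Translate the identity $p_+\#_Lb_+=1$ to infinity along a ray $\R_+\xi'$. Passing to a subsequence, we see that $p(0,\xi')$ is invertible for $\xi'\neq0$. A geometric series and Borel's lemma then give $q_0$ such that $p*_Lq_0=1-\tau$, with $\tau$ a matrix over $I$. The functions $b_\pm\#_{\pm L}\tau_\pm$ are Schwartz, so they define a matrix $q_1$ over $I$. Then $q_0+q_1$ is the inverse of $p$.

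Let $q$ be the inverse at $s_0$, and write $*_s$ for $*_{L_s}$. As $s\to s_0$, both $p_s*_sq$ and $q*_sp_s$ tend to $1$. So the $\lambda_\pm(p_s)$ have uniformly bounded inverses near $s_0$. By the construction above, the inverses $q_s$ exist and are bounded in $\cS$. The identity
\[
 q_s-q_t=q_s*_s(p_t*_tq_t-p_s*_sq_t)
\]
gives first their continuity and then, by induction, their smoothness.
\end{proof}

\begin{lemma}\label{lem:K}
Let $P$ be a principal $K$-bundle over a closed manifold $B$, and let $L:P\to\cL$ be equivariant and smooth. Then evaluation at $t=1$ is an isomorphism from $K_0(\cA(P\times[0,1],tL))$ onto $K_0(\cA(P,L))$.
\end{lemma}
\begin{proof}
Let $\cA$ be either algebra. Let $A$ be its $C^*$-completion for the supremum of the norms $\|\lambda_\pm(p)\|$. By Lemma~\ref{lem:inv}, the matrix algebras over $\cA$ are stable under holomorphic functional calculus in those over $A$. Thus $K_0(\cA)=K_0(A)$.

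Let $A_0\subset A$ be the closure of the $I$-valued elements. It contains every symbol that vanishes on $\xi_0=0$, because the functions $p_\pm$ of such a symbol are limits in $C_b^\infty$ of Schwartz functions. Restriction to $\xi_0=0$ is continuous on $A$, by spectral invariance. As every $C^*$-seminorm on smooth functions is at most the supremum norm, $A/A_0$ is the algebra of continuous functions on the bundle of unit spheres of $\{\xi_0=0\}$. By homotopy invariance, evaluation at $t=1$ is an isomorphism on $K_*(A/A_0)$.

The ideal $A_0$ is the sum of two ideals, one for each sign. Let $B_0\subset B$ be a closed set near which $P$ is trivial. Over $B_0$, the Fourier transform turns each of the two ideals into a twisted convolution algebra of $\R^{2n}$. By amenability, this is a $2n$-fold iterated crossed product by $\R$ of $C(B_0\times[0,1])$, respectively of $C(B_0)$. Evaluation at $t=1$ is equivariant at each stage, and it is an isomorphism on the $K$-theory of the coefficient algebras. By the naturality of the Connes--Thom isomorphism~\cite{Co}, it is an isomorphism on the $K$-theory of the crossed products.

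The Mayer--Vietoris sequences for a finite cover of $B$ by such sets give the same conclusion for $K_*(A_0)$. The five lemma completes the proof.
\end{proof}

\end{document}
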